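\documentclass[a4paper,12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Ss}{\mathrm{SS}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\pd}{\mathrm{p.d.}}
\newcommand{\Ok}{\mathcal{O}_{\Bbbk}}
\newcommand{\ak}{\mathbf{a}_{\Bbbk}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\pH}{{}^p\mathrm{H}}

\begin{document}

\title{Projective dimensions in the category $\mathcal{O}$\\ over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
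Lusztig's $\mathbf{a}$-function is known to give the projective dimensions
of indecomposable tilting and injective modules in the principal block of
the category $\mathcal{O}$. We determine these dimensions for the version
of this block over an arbitrary field, formed by perverse sheaves on the
flag variety. The answer is given by dimensions of Springer fibres, and it
agrees with the classical one if and only if the characteristic is not a
bad prime. It is a special case of a formula for the effect of Ringel
duality on the projective dimension of any complex. As applications, we
show that two-sided $p$-cells coincide with Kazhdan-Lusztig cells for all
good primes $p$, and we disprove a conjectured formula for the projective
dimension of twisted tilting modules.
\end{abstract}

\section{Introduction}\label{s1}

The principal block $\mathcal{O}_0$ of the category $\mathcal{O}$ of a
semi-simple complex Lie algebra is a highest weight category whose
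structural modules are indexed by the Weyl group $W$. In \cite{Ma1}
Mazorchuk conjectured that its indecomposable tilting and injective modules
have projective dimensions
\begin{equation}\label{eq1}
\pd(T(w))=\mathbf{a}(w),\qquad \pd(I(w))=2\mathbf{a}(w_0w),
\end{equation}
where $\mathbf{a}$ is Lusztig's function from \cite{Lu1}, and proved this in
type $A$. He settled all types in \cite{Ma2}. The result was later extended
to parabolic and singular blocks in \cite{CM} and to translated simple
modules in \cite{KMM1}, and it was used in \cite{KMM2} to prove that
$\mathcal{O}_0$ is Auslander regular. All this work rests on
Kazhdan-Lusztig combinatorics.

The block $\mathcal{O}_0$ is equivalent to the category of perverse sheaves
on the flag variety which are smooth along the Schubert cells. Taking
coefficients in any field $\Bbbk$ gives a highest weight category $\Ok$. In
characteristic above the Coxeter number this is Soergel's modular category
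$\mathcal{O}$, see \cite{So,AR}. Kazhdan-Lusztig polynomials no longer
describe the simple objects of $\Ok$, even for some primes which are
exponentially large in the rank (\cite{Wi}). The present paper computes the
projective dimensions of tilting and injective objects over every field,
and finds exactly when \eqref{eq1} survives.

Notation is collected in Section~\ref{s2}, where we also define a function
$\ak$ on $W$ in terms of singular supports of simple objects. In
Section~\ref{s3} we prove that \eqref{eq1} holds in $\Ok$ with $\ak$ in
place of $\mathbf{a}$. This is part of Theorem~\ref{t5}, which computes the
projective dimension of the image of an arbitrary complex under any
non-negative power of the Ringel duality functor. It follows that $\Ok$ is
always Auslander regular. The key step is the estimate in Theorem~\ref{t4}.
Over $\mathbb{C}$ that estimate is known in several forms, see
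\cite{Ma2,BFO,Lo} and \cite[Lemma~4]{KMM2}. For the modular Hecke category
a statement of the same kind is conjectured in \cite{EJ}. Our proof is
microlocal and uses no character formula.

In Section~\ref{s4} we show that $\ak=\mathbf{a}$ if and only if the
characteristic of $\Bbbk$ is not a bad prime (Theorem~\ref{t9}). Thus
\eqref{eq1} holds over every field in type $A$, it fails precisely in
characteristic $2$ in the other classical types, and it fails precisely in
characteristics $2$ and $3$ (and $5$ for $E_8$) in the exceptional types.
The use of characteristic cycles to control modular reduction comes from
Vilonen and Williamson, \cite{VW}. The passage to centralizers of
semi-simple elements is modelled on the theory of unipotent supports, see
\cite{Lu3,BDT}.

Section~\ref{s5} contains two applications. The first is that, for a good
prime $p$, the two-sided $p$-cells of $W$ are its two-sided Kazhdan-Lusztig
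cells. This was known in type $A$ (\cite{Je}); for the cells next to the two
extreme ones see \cite{MRT}. The second concerns $\mathcal{O}_0$ itself. We
express the projective dimension of a twisted tilting module through the
resolution of a twisted projective module, and show that the formula
conjectured in \cite{KMM2} fails for $\mathfrak{sl}_5$.

\section{Notation and preliminaries}\label{s2}

Let $G$ be a complex semi-simple group of adjoint type, with Lie algebra
$\mathfrak{g}$, Borel subgroup $B$, maximal torus $\mathbb{T}\subset B$, root
system $\Phi$ and Weyl group $W$. We write $l$ for the length function and
$w_0$ for the longest element. Set $\B=G/B$, $N=\dim\B$ and $X_w=BwB/B$.
Let $\Bbbk$ be a field of characteristic $p\geq 0$. A prime is {\em bad} if
it divides a coefficient of the highest root of some component of $\Phi$,
and {\em good} otherwise.

Let $\mathcal{D}$ be the bounded derived category of $\Bbbk$-sheaves on $\B$
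constructible with respect to the cells $X_w$, and let $\Ok$ be its perverse
heart. We write $\pH^j$ for perverse cohomology. The category $\Ok$ is a
highest weight category and $\mathcal{D}\cong\mathcal{D}^b(\Ok)$, see
\cite[Section~3]{BGS} and \cite[Section~2]{AR}. The simple, standard,
costandard, projective, injective and tilting objects attached to $X_w$ are
denoted by $L_w$, $\Delta_w$, $\nabla_w$, $P_w$, $I_w$ and $T_w$. To match the
indexing in \cite{Ma1} we also put $L(w)=L_{w^{-1}w_0}$, and likewise for the
other objects. For $\Bbbk=\mathbb{C}$ there is an equivalence
$\Ok\cong\mathcal{O}_0$ under which $L(w)$ has highest weight $w\cdot 0$.

For a $B$-equivariant complex $K$ on $\B$ let $\widetilde{K}$ be the
$G$-equivariant complex on $\B\times\B$ which restricts to $K$ on
$X_e\times\B$. Convolution is defined by
$M*K=p_{2*}(p_1^*M\otimes\widetilde{K})$, where $p_1,p_2$ are the
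projections and all functors are derived. We recall some facts from
\cite[Section~2]{BBM} and \cite[Section~2.3]{AR}. The functors $-*\Delta_x$
are left t-exact, and $\Delta_x*\Delta_y\cong\Delta_{xy}$ if
$l(xy)=l(x)+l(y)$. The {\em Radon transform} $\R=-*\nabla_{w_0}$ is an
auto-equivalence of $\mathcal{D}$ with inverse $-*\Delta_{w_0}$, and Verdier
duality interchanges $\R$ and $\R^{-1}$. It realizes Ringel duality:
\begin{equation}\label{eq2}
\R\Delta_w\cong\nabla_{ww_0},\qquad \R P_w\cong T_{ww_0},\qquad
\R T_{ww_0}\cong I_w.
\end{equation}

For a constructible complex $K$ on a smooth variety let $\Ss(K)$ be its
singular support and $\CC(K)$ its characteristic cycle. The latter depends
only on the function $y\mapsto\chi(K_y)$. The following facts hold over any
field, see \cite{KS,Sc,VW}. The functor $\phi_f$ of vanishing cycles of a
holomorphic function $f$, suitably shifted, is t-exact and commutes with
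proper direct images. Its stalk $(\phi_fK)_y$ is zero if
$(y,df_y)\notin\Ss(K)$. Let $\Lambda\supset\Ss(K)$ be a conic Lagrangian
subvariety and let $(y,\xi)$ be a generic point of a component $\Lambda'$ of
$\Lambda$. A {\em test function} at $(y,\xi)$ is a function $f$, defined near
$y$ and vanishing at $y$, such that the graph of $df$ meets $\Lambda$ only at
$(y,\xi)$, and transversally. For such $f$ the complex $\phi_fK$ is supported
at $y$, it is non-zero if and only if $\Lambda'\subset\Ss(K)$, and its Euler
characteristic is the multiplicity of $\Lambda'$ in $\CC(K)$. Consequently
$\Ss(K)$ is the union of the singular supports of the composition factors of
all $\pH^j(K)$. If $K$ is perverse, then $\CC(K)$ is effective with support
$\Ss(K)$.

Using the Killing form we write
$T^*\B=\{(b,\xi):\xi\in\mathfrak{n}_b\}$, where $\mathfrak{n}_b$ is the
nilradical of the Borel subalgebra fixing $b$. Let $\mu(b,\xi)=\xi$, let
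$\B_\xi=\{b:\xi\in\mathfrak{n}_b\}$ be the Springer fibre, and let
$\mathfrak{n}$ be the nilradical of $\mathrm{Lie}(B)$. Then
$\mu^{-1}(\mathfrak{n})$ is the union of the conormal bundles to the $X_w$.
For $M\in\mathcal{D}$ the set $\Ss(M)$ is a union of components of
$\mu^{-1}(\mathfrak{n})$, and $V(M)=G\cdot\mu(\Ss(M))$ is a closed union of
nilpotent orbits. Put $d(0)=\infty$ and, for $M\neq 0$,
\begin{equation}\label{eq3}
d(M)=\min_{\xi\in V(M)}\dim\B_\xi=N-\dim\mu(\Ss(M))=N-\tfrac12\dim V(M).
\end{equation}
The three expressions agree by the dimension formulae of Spaltenstein and
Steinberg, see \cite[Section~3.3]{CG}. Finally, define
\begin{displaymath}
\ak(w)=d(L_w).
\end{displaymath}
This function depends on $\Bbbk$ only through $p$. The set
$\Ss(\widetilde{L}_w)$ lies in the Steinberg variety
\begin{displaymath}
Z=\{(b_1,-\xi;b_2,\xi):\xi\in\mathfrak{n}_{b_1}\cap\mathfrak{n}_{b_2}\}
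\subset T^*(\B\times\B),
\end{displaymath}
and $V(L_w)$ is the set of all $\xi$ occurring in it. Swapping the two
factors therefore gives $\ak(w^{-1})=\ak(w)$.

\section{Projective dimensions of tilting and injective objects in
$\Ok$}\label{s3}

\subsection{Estimates for the Radon transform}\label{s3.1}

We first bound from above the degrees in which a simple object can occur in
a convolution.

\begin{lemma}\label{l1}
Let $M\in\Ok$ and let $K$ be a $B$-equivariant perverse sheaf on $\B$.
\begin{enumerate}[(a)]
\item\label{l1.1} $V(M*K)\subset V(M)$.
\item\label{l1.2} If $L_z$ is a composition factor of $\pH^j(M*K)$, then
$|j|\leq\ak(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal{K}=p_1^*M\otimes\widetilde{K}$. Local sections of $G\to\B$
identify $\mathcal{K}$ with $M\boxtimes K$ locally over the first factor, so
$\mathcal{K}$ is perverse. We have $\Ss(\widetilde{K})\subset Z$, while
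$\Ss(p_1^*M)$ consists of the points $(b_1,\eta;b_2,0)$ with
$(b_1,\eta)\in\Ss(M)$. The latter set meets $Z$ only in the zero section.
By \cite[Proposition~5.4.14]{KS}, $\Ss(\mathcal{K})$ is contained in the
fibrewise sum of the two sets. Hence
\begin{equation}\label{eq4}
(b_1,0;b_2,\xi)\in\Ss(\mathcal{K})\quad\text{implies}\quad
(b_1,\xi)\in\Ss(M).
\end{equation}
Since $p_2$ is proper, \eqref{l1.1} follows from \eqref{eq4} and
\cite[Proposition~5.4.4]{KS}.

To prove \eqref{l1.2}, choose a component of $\Ss(L_z)$ whose generic point
$(b,\xi)$ satisfies $\dim\B_\xi=\ak(z)$. Let $f$ be a test function at
$(b,\xi)$ for $\Lambda=\mu^{-1}(\mathfrak{n})$. The functor
$X\mapsto(\phi_fX)_b$ is t-exact on $\mathcal{D}$ and does not annihilate
$L_z$. So the complex
\begin{displaymath}
(\phi_f(M*K))_b\cong
R\Gamma(\B\times\{b\},\phi_{f\circ p_2}\mathcal{K})
\end{displaymath}
has non-zero cohomology in degree $j$.

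Let $(b_1,b_2)$ lie in the support of $\phi_{f\circ p_2}\mathcal{K}$ and
put $\zeta=df_{b_2}$. By \eqref{eq4} we have $(b_1,\zeta)\in\Ss(M)$, so
$\zeta\in\mathfrak{n}\cap\mathfrak{n}_{b_1}$. Thus $(b_2,\zeta)\in\Lambda$,
and the choice of $f$ forces $(b_2,\zeta)=(b,\xi)$. It follows that the
perverse sheaf $\phi_{f\circ p_2}\mathcal{K}$ is supported on the projective
variety $\B_\xi\times\{b\}$. Its hypercohomology therefore vanishes in all
degrees of absolute value greater than $\dim\B_\xi$.
\end{proof}

For the lower bound we start with the skyscraper sheaf $\Delta_e=T_e$.

\begin{lemma}\label{l2}
If $M\in\Ok$ and $j<d(M)$, then $\Ext^j(\Delta_e,M)=0$.
\end{lemma}

\begin{proof}
Let $M\neq 0$, $d=d(M)$ and $X_e=\{o\}$. By \eqref{eq3}, the cone
$\Ss(M)\cap T_o^*\B$ has dimension at most $N-d$. Hence some $d$-dimensional
subspace of $T_o^*\B$ meets it only in $0$. Choose a submanifold
$\iota:Y\hookrightarrow\B$ through $o$ which has this subspace as its
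conormal space. As $\Ss(M)$ is closed and conic, after shrinking $Y$ we may
assume that $\iota$ is non-characteristic for $M$. Then $\iota^!M[d]$ is
perverse (\cite[Section~10.3]{KS}), so its costalk at $o$ lies in
non-negative degrees. Thus the costalk of $M$ at $o$, which computes
$\Ext^*(\Delta_e,M)$, lies in degrees at least $d$.
\end{proof}

The next proof enlarges supports by convolution, as in Beilinson and
Bernstein's proof of Casselman's submodule theorem, \cite{BB}.

\begin{proposition}\label{p3}
If $M\in\Ok$ and $j<d(M)$, then $\pH^j(\R^{-1}M)=0$.
\end{proposition}

\begin{proof}
Fix $d\leq N$ and let $\mathcal{A}$ be the Serre subcategory of $\Ok$ formed
by all $M$ with $d(M)\geq d$. Let $m$ be the least integer for which the
functor $\mathrm{F}=\pH^m(-*\Delta_{w_0})$ is non-zero on $\mathcal{A}$. We
must show that $m\geq d$.

Let $s$ be a simple reflection and $s'=w_0sw_0$. Then
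\begin{displaymath}
\Delta_{w_0}*\Delta_s\cong\Delta_{s'}*\Delta_{w_0s}*\Delta_s\cong
\Delta_{s'}*\Delta_{w_0}.
\end{displaymath}
For $M\in\mathcal{A}$ the perverse cohomology of $M*\Delta_{s'}$ lies in
non-negative degrees, and it belongs to $\mathcal{A}$ by
Lemma~\ref{l1}\eqref{l1.1}. Left t-exactness of $-*\Delta_s$ and minimality
of $m$ now give
\begin{equation}\label{eq5}
\pH^0(\mathrm{F}(M)*\Delta_s)\cong\pH^m(M*\Delta_{w_0}*\Delta_s)\cong
\mathrm{F}\big(\pH^0(M*\Delta_{s'})\big).
\end{equation}

Choose $M\in\mathcal{A}$ such that the support of $A=\mathrm{F}(M)\neq 0$ has
the largest possible dimension, and let $X_w$ be a cell of that dimension in
the support. Suppose that $ws>w$ for some simple reflection $s$. The stalk
of $A*\Delta_s$ at $b\in X_{ws}$ is $R\Gamma_c(C,A)[1]$, where $C$ is the
affine line of points in relative position $s$ to $b$. One point of $C$ lies
in $X_w$. The others lie in $X_{ws}$, where $A$ vanishes. So this stalk is
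non-zero and concentrated in degree $-l(ws)$. The support of $A*\Delta_s$ has
dimension at most $l(ws)$, so $X_{ws}$ is open in it. Hence
$\pH^0(A*\Delta_s)$ is non-zero on $X_{ws}$. By \eqref{eq5} this contradicts
the choice of $M$.

Therefore $w=w_0$, and $L_{w_0}$ is a composition factor of $A$. By
\eqref{eq2},
\begin{displaymath}
0\neq\Hom_{\mathcal{D}}(P_{w_0},\R^{-1}M[m])\cong\Ext^m(T_e,M).
\end{displaymath}
Lemma~\ref{l2} gives $m\geq d$.
\end{proof}

\begin{theorem}\label{t4}
If $L_z$ is a composition factor of $\pH^j(\R^{-1}L_y)$ or of
$\pH^{-j}(\R L_y)$, then $\ak(y)\leq j\leq\ak(z)$.
\end{theorem}

\begin{proof}
For $\R^{-1}$ combine Proposition~\ref{p3} with Lemma~\ref{l1}\eqref{l1.2}.
For $\R$ apply Verdier duality, which fixes every simple object.
\end{proof}

\subsection{The dimension formula}\label{s3.2}

For $0\neq X\in\mathcal{D}$ and $n\geq 0$ put
\begin{displaymath}
\pi_n(X)=\max\{\,i+n\,\ak(y)\;:\;\Hom_{\mathcal{D}}(X,L_y[i])\neq 0\,\}.
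\end{displaymath}
The pairs $(i,y)$ appearing here are those for which $P_y$ occurs in
position $-i$ of the minimal complex of projectives representing $X$. In
particular, $\pi_0(X)$ is the projective dimension $\pd(X)$.

\begin{theorem}\label{t5}
Let $\Bbbk$ be any field.
\begin{enumerate}[(a)]
\item\label{t5.1} For all $0\neq X\in\mathcal{D}$ and $n\geq 0$ we have
$\pd(\R^nX)=\pi_n(X)$.
\item\label{t5.2} For all $w\in W$ we have $\pd(T(w))=\ak(w)$ and
$\pd(I(w))=2\ak(w_0w)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For \eqref{t5.1} it is enough to prove that $\pi_n(\R X)=\pi_{n+1}(X)$ for
all $X$ and $n$.

Suppose that
$\Hom_{\mathcal{D}}(\R X,L_y[i])\cong\Hom_{\mathcal{D}}(X,\R^{-1}L_y[i])$ is
non-zero. By Theorem~\ref{t4}, $\R^{-1}L_y$ is an iterated extension of
objects $L_z[-j]$ with $\ak(y)\leq j\leq\ak(z)$. For one of them
$\Hom_{\mathcal{D}}(X,L_z[i-j])\neq 0$, and so
\begin{displaymath}
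i+n\,\ak(y)\leq(i-j)+(n+1)\ak(z)\leq\pi_{n+1}(X).
\end{displaymath}
Conversely, suppose that
$\Hom_{\mathcal{D}}(X,L_y[i])\cong\Hom_{\mathcal{D}}(\R X,\R L_y[i])$ is
non-zero. In the same way $\Hom_{\mathcal{D}}(\R X,L_z[i+j])\neq 0$ for some
$z$ and $j$ with $\ak(y)\leq j\leq\ak(z)$, and so
\begin{displaymath}
i+(n+1)\ak(y)\leq(i+j)+n\,\ak(z)\leq\pi_n(\R X).
\end{displaymath}
This proves \eqref{t5.1}.

Taking $X=P_x$ and using \eqref{eq2}, we get $\pd(T_{xw_0})=\ak(x)$ and
$\pd(I_x)=2\ak(x)$. Since $\ak$ is invariant under inversion, this is
\eqref{t5.2}.
\end{proof}

The following extends \cite[Theorem~3]{KMM2} to all fields.

\begin{corollary}\label{c6}
The category $\Ok$ is Auslander regular: the $i$-th term of the minimal
injective coresolution of a projective object has projective dimension at
most $i$.
\end{corollary}

\begin{proof}
If $I_y$ occurs in the $i$-th term for $P_w$, then
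$\Ext^i(L_y,P_w)\cong\Hom_{\mathcal{D}}(\R^2L_y,I_w[i])$ is non-zero. Hence
$\pH^{-i}(\R^2L_y)\neq 0$. Applying Theorem~\ref{t4} twice gives
$i\geq 2\ak(y)=\pd(I_y)$.
\end{proof}

\section{Comparison with Lusztig's $\mathbf{a}$-function}\label{s4}

\subsection{Characteristic cycles and representations of $W$}\label{s4.1}

Identify the Grothendieck group of $\Ok$ with $\mathbb{Z}W$ via
$[\Delta_w]=[\nabla_w]=w$. For $f=\sum f_ww\in\mathbb{Q}W$ let $\chi_f$ be the
$G$-invariant function on $\B\times\B$ with value $(-1)^{l(w)}f_w$ at
$(B,wB)$. If $f=[L_w]$, this is the stalkwise Euler characteristic of
$\widetilde{L}_w$. Let $V(f)$ be the set of all $\xi$ occurring in the
support of the cycle $\CC(\chi_f)$ on $Z$. By effectiveness, $V([M])=V(M)$
for $M\in\Ok$.

Up to a global sign, $f\mapsto\CC(\chi_f)$ is an isomorphism of
$\mathbb{Q}W$ with the convolution algebra of top-dimensional cycles on $Z$.
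The convolution action on $H_*(\B_\xi,\mathbb{Q})$ is the Springer
representation, normalized to be trivial for regular $\xi$. See
\cite{KT,Gi} and \cite[Sections~3.4 and 3.5]{CG}. These statements concern
functions and cycles, so they do not involve $\Bbbk$. For an orbit
$\mathbb{O}\ni\xi$ let $E_{\mathbb{O}}=H_{\mathrm{top}}(\B_\xi)^{A}$, where
$A$ is the component group of the centralizer of $\xi$. This is a simple
$W$-module. We shall use three consequences.
\begin{enumerate}[(V1)]
\item $V(gfh)\subset V(f)$ for all $f,g,h\in\mathbb{Q}W$.
\item If $f$ acts non-trivially on $H_*(\B_\xi)$, then $\xi\in V(f)$.
\item If $M\in\Ok$ and $V(M)=\overline{\mathbb{O}}$, then
$[M]E_{\mathbb{O}}\neq 0$.
\end{enumerate}
The first two hold because convolution preserves the coordinate $\xi$. For
the third, the cycles lying over $\overline{\mathbb{O}}$, modulo those lying
over its boundary, form the bimodule
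$(H_{\mathrm{top}}(\B_\xi)\otimes H_{\mathrm{top}}(\B_\xi))^A$. The image of
$[M]$ there is a non-zero, non-negative combination of products of
components of $\B_\xi$. So its average over $A\times A$, which is its
component in $E_{\mathbb{O}}\otimes E_{\mathbb{O}}$, is non-zero.

For $\Bbbk=\mathbb{Q}$ the class $[L_w]$ is the signed Kazhdan-Lusztig
element $C_w$, specialized at $q=1$. By \cite{BV,BoB,Jo,Lu1} we have
\begin{equation}\label{eq6}
V(C_w)=\overline{\mathbb{O}(w)},\qquad
\mathbf{a}(w)=N-\tfrac12\dim\mathbb{O}(w),
\end{equation}
where $w\mapsto\mathbb{O}(w)$ induces a bijection from the two-sided cells
to the special nilpotent orbits. For a simple $W$-module $E$ let
$\mathbf{a}(E)$ be the value of $\mathbf{a}$ on the two-sided cell to which
$E$ belongs. The span of $\{C_y:\mathbf{a}(y)>m\}$ is the common annihilator
of all $E$ with $\mathbf{a}(E)\leq m$.

We also need a result of Lusztig. For $\gamma\in\mathbb{T}$ let $H$ be the
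connected centralizer of $\gamma$, with root system $\Phi_H$, Weyl group
$W_H$ and flag variety $\B^H$.

\begin{proposition}[Lusztig]\label{p7}
For every simple $W$-module $E$ there are $\gamma\in\mathbb{T}$ and a
nilpotent $\xi\in\mathrm{Lie}(H)$ such that $\dim\B_\xi=\mathbf{a}(E)$ and
$E$ occurs in $\Ind_{W_H}^WH_*(\B^H_\xi)$.
\end{proposition}

\begin{proof}
In the language of character sheaves this is part of
\cite[Theorem~2.4]{Lu3}. We deduce it from \cite{Lu2}. Let $\widetilde{W}$ be
the semi-direct product of $W$ with the weight lattice, and let
$\psi:\mathbb{C}\widetilde{W}\to\widetilde{J}$ be Lusztig's homomorphism to
its asymptotic algebra. By \cite[Theorems~4.2 and 4.8]{Lu2}, for a simple
$\widetilde{J}$-module $S$ the module $\psi^*S$ is the specialization at
$q=1$ of a standard module attached to some pair $(\gamma,\xi)$ as above, and
$\dim\B_\xi$ is the $\mathbf{a}$-value of the cell of $S$. As a $W$-module,
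this specialization is a summand of $\Ind_{W_H}^WH_*(\B^H_\xi)$, see
\cite{Ka,Re}. (Signs are normalized so that $\mathbf{a}$-value $0$ gives the
trivial $W$-module.)

The asymptotic algebra $J\cong\mathbb{C}W$ of $W$ is a non-unital subalgebra
of $\widetilde{J}$, compatibly with $\mathbf{a}$. A primitive idempotent of
$J$ belonging to $E$ does not lie in the Jacobson radical of
$\widetilde{J}$, so it acts non-trivially on some simple $S$. The cell of $S$
then has $\mathbf{a}$-value $\mathbf{a}(E)$. By the definition of $\psi$, the
subspace $JS$ is a $W$-submodule of $\psi^*S$ on which $W$ acts through
$\mathbb{C}W\cong J$. Hence it contains $E$.
\end{proof}

\subsection{Restriction to fixed points}\label{s4.2}

The characteristic of $\Bbbk$ enters through the following microlocal form
of the Lefschetz fixed point formula.

\begin{lemma}\label{l8}
Let $\gamma$ be an automorphism of a smooth variety $Y$, of finite order
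invertible in $\Bbbk$. Let $K$ be a $\langle\gamma\rangle$-equivariant
constructible complex such that $\gamma$ acts trivially on the cohomology of
$K_y$ for all $y\in Y^\gamma$. Then, under the identification
$T^*(Y^\gamma)=(T^*Y)^\gamma$, the support of $\CC(K|_{Y^\gamma})$ is
contained in $\Ss(K)$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be a component of $\Ss(K|_{Y^\gamma})$ which is not contained
in $\Ss(K)$. Take a generic point $(y,\xi)\in\Lambda'$ and a test function
$g$ on $Y^\gamma$ at this point. Choose local coordinates at $y$ in which
$\gamma$ is linear, and let $f$ be the composition of $g$ with the
equivariant linear projection onto $Y^\gamma$. Then $f$ is invariant and
$df_y=\xi$. Let $F$ be the Milnor fibre of $f$ in a small invariant closed
ball. Then $F^\gamma$ is a Milnor fibre of $g$.

Since $(y,\xi)\notin\Ss(K)$, the equivariant map $K_y\to R\Gamma(F,K)$ is an
isomorphism. We compare the virtual Brauer characters of the two sides at
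$\gamma$ (ordinary characters if $p=0$). The left side gives $\chi(K_y)$. For
the right side, choose a finite invariant triangulation of the compact
subanalytic set $F$, such that the cohomology sheaves of $K$ are constant on
open simplices and every simplex preserved by $\gamma$ is fixed pointwise.
The character is the sum of the characters of $R\Gamma_c$ over the orbits of
open simplices. An orbit with more than one element gives a module induced
from a proper subgroup, whose character vanishes at $\gamma$. On the
contribution of a fixed simplex $\gamma$ acts trivially. Hence
$\chi(K_y)=\chi(R\Gamma(F^\gamma,K))$. This says that
$\phi_g(K|_{Y^\gamma})_y$ has Euler characteristic zero, so $\Lambda'$ has
multiplicity zero in $\CC(K|_{Y^\gamma})$.
\end{proof}

\subsection{Good and bad primes}\label{s4.3}

\begin{theorem}\label{t9}
\begin{enumerate}[(a)]
\item\label{t9.1} For all $w\in W$ we have
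$V(L_w)\subset\overline{\mathbb{O}(w)}$ and $\ak(w)\geq\mathbf{a}(w)$.
\item\label{t9.2} If $p$ is zero or good, then
$V(L_w)=\overline{\mathbb{O}(w)}$ and $\ak(w)=\mathbf{a}(w)$ for all $w$.
\item\label{t9.3} If $p$ is bad, then $\ak(w)>\mathbf{a}(w)$ for some $w$.
\end{enumerate}
Consequently, each of the formulae \eqref{eq1} holds in $\Ok$ for all
$w\in W$ if and only if $p$ is not a bad prime.
\end{theorem}

The last assertion follows from the others and Theorem~\ref{t5}.

\begin{proof}[Proof of \eqref{t9.1}]
For $p=0$ this is \eqref{eq6}. For $p>0$ the intersection cohomology sheaf
of $\overline{X_w}$ over $\mathbb{Z}_p$ is torsion-free, so its modular
reduction is perverse (\cite[Section~2]{Ju}). The reduction has class $C_w$
and has $L_w$ as a composition factor. Hence $V(L_w)\subset V(C_w)$, and we
apply \eqref{eq3} and \eqref{eq6}.
\end{proof}

\begin{proof}[Proof of \eqref{t9.2}]
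Put $f=[L_w]$. By unitriangularity, $C_w$ has coefficient $1$ in the
expansion of $f$ in the basis $\{C_y\}$. So $f$ is not in the span of
$\{C_y:\mathbf{a}(y)>\mathbf{a}(w)\}$, and there is a simple module $E$ with
$fE\neq 0$ and $\mathbf{a}(E)\leq\mathbf{a}(w)$. Choose $\gamma$, $H$ and
$\xi$ for $E$ as in Proposition~\ref{p7}.

We may assume that $\gamma$ has finite order invertible in $\Bbbk$. Indeed,
the centre of $H$ has character group $\mathbb{Z}\Phi/\mathbb{Z}\Phi_H$,
which has no $p$-torsion if $p$ is good (\cite[I.4]{SS}). So elements of such
order are Zariski dense in the centre. The central elements whose connected
centralizer is exactly $H$ form an open subset, which contains $\gamma$ and
is thus non-empty.

Let $W^H$ be the set of all $x\in W$ which map the positive roots of $H$ to
positive roots. It is a set of representatives for $W/W_H$. The element $f$
acts on
\begin{displaymath}
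\Ind_{W_H}^WH_*(\B^H_\xi)=\bigoplus_{x\in W^H}x\otimes H_*(\B^H_\xi)
\end{displaymath}
by the matrix with entries $f^{x,y}=\sum_{v\in W_H}f_{xvy^{-1}}v$. As
$fE\neq 0$, some $f^{x,y}$ acts non-trivially on $H_*(\B^H_\xi)$. By (V2) for
the group $H$, the element $\xi$ occurs in the support of
$\CC(\chi_{f^{x,y}})$.

Now $Hx^{-1}B/B\times Hy^{-1}B/B\cong\B^H\times\B^H$ is a connected component
of $(\B\times\B)^\gamma$. The pair $(x^{-1}B,vy^{-1}B)$ has relative position
$v$ for $H$ and $xvy^{-1}$ for $G$. The sign character of $W$ restricts to
that of $W_H$, so $\chi_f$ restricts to $\pm\chi_{f^{x,y}}$ on this
component. All stabilizers for the action of $G$ on $\B\times\B$ are
connected. Hence $\gamma$ acts trivially on the stalks of $\widetilde{L}_w$
at its fixed points, and Lemma~\ref{l8} applies. The identification in that
lemma preserves the coordinate $\xi$, if we use the restriction of the
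Killing form on $\mathrm{Lie}(H)$. We conclude that $\xi\in V(L_w)$, and
therefore
\begin{displaymath}
\ak(w)\leq\dim\B_\xi=\mathbf{a}(E)\leq\mathbf{a}(w).
\end{displaymath}
By \eqref{t9.1} equality holds. So the closed subset $V(L_w)$ of the
irreducible variety $\overline{\mathbb{O}(w)}$ has full dimension, and the
two coincide.
\end{proof}

\begin{proof}[Proof of \eqref{t9.3}]
Suppose that $w$ lies in the Weyl group of a standard Levi subgroup. Then
$L_w$ is the direct image of the corresponding sheaf on the flag variety of
that subgroup. The direct image changes $\mu(\Ss)$ by adding the nilradical
of the parabolic subalgebra. By \eqref{eq3}, the numbers $\ak(w)$ and
$\mathbf{a}(w)=\mathbf{a}_{\mathbb{Q}}(w)$ may thus be computed in the Levi
subgroup. This reduces the claim to the pairs $(\Phi,p)$ in the following
table.
\begin{displaymath}
\setlength{\arraycolsep}{3.5pt}
\begin{array}{|c||c|c|c|c|c|c|c|}
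\hline
\Phi & B_2 & D_4 & G_2 & G_2 & F_4 & E_6 & E_8\\
\hline
p & 2 & 2 & 2 & 3 & 3 & 3 & 5\\
\hline
\Phi_\lambda & 2A_1 & 4A_1 & 2A_1 & A_2 & 2A_2 & 3A_2 & 2A_4\\
\hline
\mathbb{O}_\lambda & (2^2,1) & (3,2^2,1) & \tilde{A}_1 & A_1 &
\tilde{A}_2+A_1 & 2A_2+A_1 & A_4+A_3\\
\hline
\end{array}
\end{displaymath}
In each case choose a simple coroot with coefficient $p$ in the highest root
of $\Phi^\vee$. Let $\varpi$ be the corresponding fundamental weight and put
$\lambda=\varpi/p$. The type of the integral root system $\Phi_\lambda$ is
read off from the extended Dynkin diagram of $\Phi^\vee$. Let $\mathsf{L}$ be
the simple $\mathfrak{g}$-module of highest weight $\lambda$. Since
$\lambda+\rho$ is dominant and regular, the associated variety of the
annihilator of $\mathsf{L}$ is the closure of the orbit $\mathbb{O}_\lambda$
for which $E_{\mathbb{O}_\lambda}$ is the Macdonald representation attached
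to $\Phi_\lambda$ (\cite{BV,Jo}). These orbits are listed in the last row,
see \cite{Som}. None of them is special.

Let $\widetilde{\B}\to\B$ be the basic affine space of the simply connected
cover of $G$; it is a torus bundle over $\B$. Localization and the
Riemann-Hilbert correspondence turn $\mathsf{L}$ into a simple perverse sheaf
on $\widetilde{\B}$. This sheaf is the intermediate extension of a rank one
local system on the preimage of a Schubert cell, and its monodromy along the
torus is given by $p$-th roots of unity. Its singular support is pulled back
from a subvariety $\Lambda\subset T^*\B$ with
$G\cdot\mu(\Lambda)=\overline{\mathbb{O}_\lambda}$ (\cite{BoB}).

Form the same intermediate extension over $\mathbb{Z}_p[\zeta]$, where
$\zeta$ is a primitive $p$-th root of unity, and reduce it modulo
$\zeta-1$. The result is a perverse $\mathbb{F}_p$-sheaf with the same
characteristic cycle and with trivial monodromy along the torus. So its
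composition factors are shifted pull-backs of certain $L_w$, and the
corresponding closed sets $V(L_w)$ have union
$\overline{\mathbb{O}_\lambda}$. For one of these $w$ we get
$V(L_w)=\overline{\mathbb{O}_\lambda}$. As $\mathbb{O}(w)$ is special and
$\mathbb{O}_\lambda$ is not, the inclusion in \eqref{t9.1} is strict. Hence
$\ak(w)>\mathbf{a}(w)$.
\end{proof}

\begin{example}\label{ex10}
Let $\Phi$ be of type $B_2$ and $p=2$. Name the simple reflections $s,t$ so
that $\overline{X_{sts}}$ is the unique singular Schubert variety. For
$w\neq sts$ we have $[L_w]=C_w$. The proof above then shows that $V(L_{sts})$
is the closure of the minimal orbit, so $\ak(sts)=2$. We obtain:
\begin{displaymath}
\begin{array}{|r||c|c|c|c|c|c|c|c|}
\hline
w & e & s & t & st & ts & sts & tst & w_0\\
\hline
\pd(T(w)) & 0 & 1 & 1 & 1 & 1 & 2 & 1 & 4\\
\hline
\pd(I(w)) & 8 & 2 & 4 & 2 & 2 & 2 & 2 & 0\\
\hline
\end{array}
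\end{displaymath}
\end{example}

\begin{remark}\label{r11}
For bad $p$ the number $\ak(w)$ is still determined by the class $[L_w]$,
since $V(L_w)=V([L_w])$. We do not have a description of it which avoids
knowing this class.
\end{remark}

\section{Some applications}\label{s5}

\subsection{Two-sided $p$-cells}\label{s5.1}

Let $p>0$. Let $\{c_w\}\subset\mathbb{Z}W$ be the specialization at $v=1$ of
the $p$-canonical basis defined by parity sheaves on the flag variety of the
Langlands dual group. The $p$-canonical basis has structure constants in
$\mathbb{Z}_{\geq 0}[v^{\pm 1}]$, and inversion in $W$ sends $c_w$ to
$c_{w^{-1}}$ (\cite[Section~4]{JW}). Write $y\preceq w$ if $c_w$ occurs in
$c_ac_yc_b$ for some $a,b\in W$. By positivity this is a pre-order, and its
equivalence classes are the {\em two-sided $p$-cells} of \cite{Je}.

\begin{theorem}\label{t12}
If $p$ is good, then the two-sided $p$-cells of $W$ coincide with its
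two-sided Kazhdan-Lusztig cells.
\end{theorem}

\begin{proof}
As $p$ is good, $[T_w]=c_w$ by \cite[Section~2]{AR}. The elements of $W$ are
orthonormal for the Euler form $\langle\,,\rangle$. By \eqref{eq2}, the
basis dual to $\{c_w\}$ consists of the elements $q_w=[L_{ww_0}]w_0$. Hence
the coefficient of $q_y$ in $c_{a^{-1}}q_wc_{b^{-1}}$ equals that of $c_w$ in
$c_ac_yc_b$, and in particular it is non-negative. If $f$ is a non-negative
integral combination of the $q_y$, then $fw_0$ is the class of an object of
$\Ok$. So $V(f)=V(fw_0)$ is the union of the $V(q_y)$ which occur, and (V3)
applies to $f$.

By Theorem~\ref{t9} we have $V(q_w)=\overline{\mathbb{O}(ww_0)}$.
Multiplication by $w_0$ permutes the two-sided Kazhdan-Lusztig cells, so
these cells are the fibres of $w\mapsto V(q_w)$. If $y\preceq w$, then
$V(q_y)\subset V(q_w)$ by the previous paragraph and (V1). Thus every
$p$-cell lies in a single Kazhdan-Lusztig cell.

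Conversely, let $V(q_y)=V(q_w)=\overline{\mathbb{O}}$. The span $I$ of
$\{c_z:y\preceq z\}$ is a two-sided ideal in the semi-simple algebra
$\mathbb{Q}W$, so $c_y\in c_yI$. Hence $c_y$ occurs in $c_yc_z$ for some
$z\succeq y$, that is, $q_y$ occurs in $q_yc_{z^{-1}}$. Together with (V1)
this gives $V(q_yc_{z^{-1}})=\overline{\mathbb{O}}$. By (V3), both
$c_{z^{-1}}$ and $q_w$ act non-trivially on the simple module
$E_{\mathbb{O}}$. So $q_wgc_{z^{-1}}\neq 0$ for some $g\in W$, and for some
$h\in W$ we have
\begin{displaymath}
0\neq\langle q_wgc_{z^{-1}},h\rangle=\langle q_w,hc_zg^{-1}\rangle.
\end{displaymath}
Therefore $y\preceq z\preceq w$. By symmetry, also $w\preceq y$.
\end{proof}

\subsection{Twisted tilting modules in $\mathcal{O}_0$}\label{s5.2}

We return to the classical block $\mathcal{O}_0$. Let $\theta_y$ be the
indecomposable projective functor with $\theta_yP(e)\cong P(y)$, and let
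$\mathrm{T}_x$ be the twisting functor. The twisted projective and twisted
tilting modules are the modules $\theta_y\Delta(x)$ and $\theta_y\nabla(x)$.
The question of their projective dimensions was raised in \cite{Ma1}. In
\cite[Section~10]{KMM2} it is conjectured that
\begin{equation}\label{eq7}
\pd(\theta_y\nabla(w_0x))=\pd(\theta_y\Delta(x))+\mathbf{a}(w_0y).
\end{equation}
The cases $x=e$ and $x=w_0$ together are equivalent to \eqref{eq1}.

We use the following properties from \cite{AS,MS}. The derived functors
$\mathcal{L}\mathrm{T}_x$ are equivalences which commute with projective
functors, and modules with a Verma flag are acyclic for them. We have
$\mathrm{T}_u\Delta(x)\cong\Delta(ux)$ if $l(ux)=l(u)+l(x)$, and
$\mathcal{L}\mathrm{T}_sL(z)\cong L(z)[1]$ if $s$ is a simple reflection with
$sz>z$. The functor $\mathrm{T}_{w_0}$ sends $\Delta(x)$ to $\nabla(w_0x)$,
$P(x)$ to $T(w_0x)$, and $T(w_0x)$ to $I(x)$.

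\begin{corollary}\label{c13}
For all $x,y\in W$ we have
\begin{displaymath}
\pd(\theta_y\nabla(w_0x))=\max\{\,i+\mathbf{a}(w_0z)\;:\;
\Ext^i_{\mathcal{O}}(\theta_y\Delta(x),L(z))\neq 0\,\}.
\end{displaymath}
\end{corollary}

\begin{proof}
The two multiplicities considered in Theorem~\ref{t4} are the dimensions of
$\Ext^j(\R P_z,L_y)$ and $\Ext^j(L_y,\R^{-1}I_z)$. The functors
$\mathcal{L}\mathrm{T}_{w_0}$ and $\R$ agree on projective objects, and their
inverses agree on injective objects. So Theorem~\ref{t4}, and with it
Theorem~\ref{t5}\eqref{t5.1}, holds for $\mathcal{L}\mathrm{T}_{w_0}$. Apply
this to $X=\theta_y\Delta(x)$ with $n=1$.
\end{proof}

\begin{proposition}\label{p14}
Let $\mathfrak{g}=\mathfrak{sl}_5$, $x=s_3s_4s_3s_2s_1$ and $y=s_2s_1s_3$.
Then
\begin{displaymath}
\pd(\theta_y\nabla(w_0x))=6,\qquad \pd(\theta_y\Delta(x))=3,\qquad
\mathbf{a}(w_0y)=4.
\end{displaymath}
In particular, \eqref{eq7} is false.
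\end{proposition}

\begin{proof}
Put $u=s_3s_4s_3$ and $z=s_1s_2s_1s_3$. If $w$ has Robinson-Schensted shape
$\nu$, then $\mathbf{a}(w_0w)=\sum_i\binom{\nu_i}{2}$. For $w=y$,
$s_1s_4s_3$, $z$ and $s_1u$ the shapes are $(3,2)$, $(3,2)$, $(3,1,1)$ and
$(2,2,1)$, so $\mathbf{a}(w_0w)$ equals $4$, $4$, $3$ and $2$ respectively.

The projective resolutions of tilting modules for $\mathfrak{sl}_3$ (see
\cite[Section~3.5]{KMM2}) give, by parabolic induction, the exact sequences
\begin{gather*}
0\to P(s_1)\to P(s_1s_2s_1)\to\theta_{s_2s_1}\Delta(s_2s_1)\to 0,\\
0\to P(s_4s_3)\to P(u)\to\theta_{s_3}\Delta(u)\to 0.
\end{gather*}
Apply $\theta_{s_3}$ to the first and $\theta_{s_1}$ to the second. With
$M=\theta_y\Delta(s_2s_1)$ we get
\begin{gather}
0\to P(s_1s_3)\to P(z)\to M\to 0,\label{eq8}\\
0\to P(s_1s_4s_3)\to P(s_1u)\to\theta_{s_1s_3}\Delta(u)\to 0.\label{eq9}
\end{gather}
Let $X=\theta_y\Delta(x)\cong\mathrm{T}_uM$. Applying $\mathrm{T}_u$ to
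\eqref{eq8} and using \eqref{eq9}, we obtain the exact sequence
\begin{displaymath}
0\to P(s_1s_4s_3)\to P(s_1u)\to\theta_z\Delta(u)\to X\to 0.
\end{displaymath}
The module $\Delta(u)$ has a projective resolution of length $l(u)=3$.
Applying $\theta_z$ resolves $\theta_z\Delta(u)$ by modules $P(w)$ with $w$
above $z$ in the two-sided order, and these satisfy
$\mathbf{a}(w_0w)\leq\mathbf{a}(w_0z)=3$. Hence $\pd(X)\leq 3$, and the
maximum in Corollary~\ref{c13} is at most $\max\{3+3,\,1+2,\,2+4\}=6$.

Finally, $s_3z>z$ and $s_4z>z$, so
$\mathcal{L}\mathrm{T}_uL(z)\cong L(z)[3]$. Therefore
\begin{displaymath}
\Ext^3_{\mathcal{O}}(X,L(z))\cong\Hom_{\mathcal{O}}(M,L(z)),
\end{displaymath}
which is non-zero by \eqref{eq8}. So both bounds are attained.
\end{proof}

\begin{remark}\label{r15}
We do not obtain a closed formula for $\pd(\theta_y\Delta(x))$. That part of
the question from \cite{Ma1} remains open.
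\end{remark}

\end{document}
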